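\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\mean}[1]{\left\langle #1\right\rangle}

\begin{document}

\title{Effective Counting in Almost Every Ellipsoid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for almost every unimodular lattice in $\R^d$, $d\ge 2$, the number of lattice points in the ball of radius $R$ differs from the volume by $O(R^{\beta+\eps})$, where $\beta=\frac{d-1}{2}+\frac{d-1}{2(d^2+d-1)}$. This improves the exponent $d/2$ of W.~M.~Schmidt in every dimension, and is within $\frac1{2d}$ of the conjectured exponent. In the plane it gives the exponent $3/5$ in the Gauss circle problem for almost every ellipse.
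\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the Gauss circle problem, and its analogue in higher dimensions, for a typical lattice. Fix $d\ge2$, let $X=\SL_d(\R)/\SL_d(\Z)$ be the space of unimodular lattices in $\R^d$, and let $\mu$ be its invariant probability measure. For $L\in X$ define the {\em remainder} $\Delta(L,R)$ by
\[
\#\{v\in L:|v|\le R\}=\omega_dR^d+\Delta(L,R),
\]
where $\omega_d$ is the volume of the unit ball. No lattice satisfies $\Delta(L,R)=o(R^{(d-1)/2})$. It is conjectured that for $\mu$-a.e.\ $L$ and every $\eps>0$,
\begin{equation}\label{eq:conj}
\Delta(L,R)=O\big(R^{\frac{d-1}{2}+\eps}\big);
\end{equation}
see G\"otze \cite{Go98} and Kelmer \cite{Kel}. For $d=2$ this is the generic case of Hardy's conjecture.

Bounds of this strength are known in the mean. One may average over the lattice, as in \cite{PT,HIW}, or over the radius for a typical lattice, as in \cite{Kel}. Much less is known when the lattice is fixed and the bound is required for {\em all} large radii. In 1960 Schmidt \cite{Sch60} proved that almost every $L$ satisfies
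\begin{equation}\label{eq:schmidt}
\Delta(L,R)=O\big(R^{\frac d2+\eps}\big),
\end{equation}
which is essentially the square root of the volume. Jarn\'ik \cite{Jar} had obtained the same exponent for almost all diagonal forms with $d\ge4$. To our knowledge \eqref{eq:schmidt} has remained the best result for typical lattices when $d\ge4$.

For $d=2,3$ the best exponents known to us for typical lattices are those which hold for all lattices. These are Huxley's $131/208=0.6298\ldots$ \cite{Hux} and Guo's $231/158=1.462\ldots$ \cite{Guo}. For the standard lattices $\Z^2$ and $\Z^3$ one has the exponents $0.6289\ldots$ of Li and Yang \cite{LY} and $21/16$ of Heath-Brown \cite{HB}. The planar results come from the Bombieri--Iwaniec method, whose known limit is $5/8$.

We improve all of these exponents for typical lattices. Throughout, $f\ll g$ and $f=O(g)$ mean that $|f|\le Cg$, and $f\asymp g$ means $f\ll g\ll f$. We put $e(r)=e^{2\pi ir}$ and
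\[
\theta=\frac{d-1}{2(d^2+d-1)},\qquad \beta=\frac{d-1}{2}+\theta .
\]

\begin{theorem}\label{thm:main}
Let $d\ge2$. For $\mu$-a.e.\ $L\in X$, every $\eps>0$ and all $R\ge1$,
\[
\Delta(L,R)=O_{L,\eps}\big(R^{\beta+\eps}\big).
\]
\end{theorem}

For $d=2,3,4$ the exponent $\beta$ equals $\frac35$, $\frac{12}{11}$, $\frac{30}{19}$. In every dimension $\theta<\frac1{2d}$. Thus the square root bound \eqref{eq:schmidt} is not the truth in any dimension, and the exponent in \eqref{eq:conj} is correct up to a quantity which tends to zero with $1/d$.

Equivalently, Theorem \ref{thm:main} counts the integer points in the dilates of Lebesgue-almost every ellipsoid centered at the origin. It also shows that on almost every flat $d$-torus, the number of Laplace eigenvalues up to $\lambda^2$ obeys Weyl's law with remainder $O(\lambda^{\beta+\eps})$.

We deduce Theorem \ref{thm:main} from a mean estimate in which the supremum over the radius stands inside the integral.

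\begin{theorem}\label{thm:maximal}
For every compact $\cK\subset X$, every $\eps>0$ and all $T\ge2$,
\[
\int_{\cK}\ \sup_{R\le T}|\Delta(L,R)|\,d\mu(L)\ll_{\cK,\eps}T^{\beta+\eps}.
\]
\end{theorem}

We do not prove the full conjecture \eqref{eq:conj}, in any dimension. The loss $\theta$ comes from the vectors of the dual lattice of length about $R^{1/(d^2+d-1)}$. For shorter vectors our method gives nothing beyond the triangle inequality.

\subsection{Ingredients of the proofs}
The plan is the one by which Nevo, R\"uhr and Weiss \cite{NRW} obtained a power saving in the count of saddle connections on almost every translation surface. A smoothed count is split into a main part and a part coming from the cusp of moduli space. The main part is controlled by a moment estimate for the invariant measure. The cusp part is controlled in $L^1$, and the position of the cut is optimized. The Borel--Cantelli lemma and the monotonicity of the count then give a bound for all radii, almost everywhere.

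In \cite{NRW} the moment is the second, and it is supplied by a spectral gap. Here even the optimal second moment estimate only returns \eqref{eq:schmidt}, because too many radii have to be controlled at once. To reach higher moments we view the count as a function of the quadratic form $q$ defining the ellipsoid. Each vector $x$ of the lattice, or of its dual, contributes a function of $q(x)$, and $q(x)$ is {\em linear} in $q$. So the count is a sum of plane waves whose frequencies lie on the cone of symmetric matrices of rank one. Decoupling for the quadratic Parsell--Vinogradov system, due to Bourgain and Demeter \cite{BD15,BD16} and to Guo and Zhang \cite{GZ}, then shows that the contributions of different thin sectors cancel in $L^p$ for $p\le 2d+2$. The cusp enters through sectors which contain abnormally many lattice points, and we remove these first.

Several devices are borrowed. The passage from a surface to the cone over it follows Pramanik and Seeger \cite{PS}; see also \cite[\S8]{BD15}. The passage from an $L^p$ bound in all parameters to a maximal bound is the one used for circular averages in \cite{MSS}. Decoupling for cones has been applied within the Bombieri--Iwaniec method \cite{BW,LY}, which plays no role here. Higher moments over the space of forms were used by Germain and Rydin Myerson \cite{GM} to obtain upper bounds for the number of points of a typical lattice in a thin shell.

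\section{Preliminaries}

We fix a compact set $\cK\subset X$, and enlarge it so that it is preserved by the duality $L\mapsto L^*$. Duality also preserves $\mu$. Implicit constants may depend on $d$, on $\cK$, on fixed cutoff functions, on a small $\eps>0$ and on an arbitrarily large exponent $A$. A quantity is {\em negligible} if it is $O(T^{-A})$ for every $A$.

\subsection{Mean value formulas and the functions $\delta_j$}
Let $\delta_j(L)$ be the least covolume of a rank $j$ sublattice of $L$, so that $\delta_0=\delta_d=1$. An $r$-tuple in $L$ is {\em primitive} if it extends to a basis of $L$.

\begin{theorem}[\cite{Sie,Rog,Thu}]\label{thm:mean}
Let $1\le r<d$. There are constants $c_r,c_r'$ such that for all Borel $f\ge0$ on $(\R^d)^r$ and all $t>0$,
\begin{gather}
\int_X\sum_{V\in L^r\ \mathrm{primitive}}f(V)\,d\mu(L)=c_r\int f(V)\,dV,\label{eq:siegel}\\
\int_X\#\{\text{primitive sublattices of $L$ of rank $r$ and covolume}\le t\}\,d\mu(L)=c'_rt^d .\notag
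\end{gather}
In particular $\mu\{\delta_r\le t\}\ll t^d$.
\end{theorem}

For $r=d$ the sum over bases unfolds $\mu$ to Haar measure on the matrices of determinant $\pm1$. Lebesgue measure on matrices is a constant multiple of the product of this measure with $\lambda^{d^2-1}d\lambda$, where $\lambda$ is the scaling factor. Together with \eqref{eq:siegel} this gives, for all $1\le r\le d$,
\begin{equation}\label{eq:unfold}
\int_1^2\int_X\sum_{V\in(\lambda L)^r\ \mathrm{primitive}}f(V)\,d\mu(L)\,d\lambda\ll\int f(V)\,dV .
\end{equation}

We also need two standard facts from the geometry of numbers.

\begin{lemma}[See \cite{Sch68}]\label{lem:schmidt}
{\rm(a)} For $L\in X$ and $t>0$, the number of $v\in L$ with $|v|\le t$ is $O(\max_{0\le j\le d}t^j/\delta_j(L))$.

{\rm(b)} For $1\le r\le4$ and $h\ge1$, the number of rank $r$ sublattices of $\Z^4$ of covolume at most $h$ is $O(h^4)$.
\end{lemma}

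\subsection{Quadratic forms and sectors}
We identify quadratic forms on $\R^d$ with symmetric matrices. With the trace pairing, $q(x)$ is the inner product of $q$ with $x\otimes x$. Let
\[
\Omega_j=\{q:\ 2^{-j}|x|^2\le q(x)\le 2^j|x|^2\text{ for all }x\}.
\]
Each $\Omega_j$ is preserved by $q\mapsto q^{-1}$, and this map has bounded Jacobian on it. For a function $F$ on $\Omega_3$ define
\[
F^*(q)=\sup_{1/4\le s\le4}|F(sq)|\qquad(q\in\Omega_1).
\]
If $F$ also depends on $L$, we write
\[
\mean{F}=\int_\cK\int_{\Omega_1}F^*(L,q)\,dq\,d\mu(L).
\]

Given $M\ge1$, let $\rho$ be the least power of $2$ with $\rho\ge M^{-1/(d-1)}$. To $x\in\R^d\smallsetminus\{0\}$ we attach the first index $i$ for which $|x_i|$ is maximal, and the dyadic cube of side $\rho$ in $[-1,1]^{d-1}$ containing $(x_j/x_i)_{j\ne i}$, with a fixed convention on boundaries. The vectors with given index and cube form a {\em sector}. We obtain a partition $\cT_M$ of $\R^d\smallsetminus\{0\}$ into $\asymp M$ sectors, each of solid angle $\asymp1/M$.

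\section{Decoupling and a maximal inequality}

\subsection{Decoupling for the quadratic moment surface}
The main external input is the following result. It is due to Bourgain and Demeter for $d=2,3$, and to Guo and Zhang in general. For the formulation in terms of Fourier supports see also \cite{GOZZ}.

\begin{theorem}[\cite{BD15,BD16,GZ}]\label{thm:dec}
Let $2\le p\le 2d+2$, let $\eta\le1$ be a power of $2$, and let $J$ run over the dyadic cubes of side $\eta$ in $[0,1]^{d-1}$. Suppose that the Fourier transform of $f_J$ is supported within distance $O(\eta^2)$ of
$\{(t,(t_it_j)_{i\le j}):t\in J\}$. Then
\[
\Big\|\sum_Jf_J\Big\|_p\ll\eta^{-(d-1)(\frac12-\frac1p)-\eps}\Big(\sum_J\|f_J\|_p^p\Big)^{1/p}.
\]
\end{theorem}

For general $p\geq 2$ the exponent in \cite{GZ} is the maximum of $(d-1)(\frac12-\frac1p)$ and the numbers $j-j(j+3)/p$ with $1\le j\le d-1$. The first of these is the largest in the stated range.

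\subsection{A maximal inequality for sums of plane waves}

\begin{proposition}\label{prop:max}
Let $2\le p\le2d+2$, $\Lambda\ge2$ and $1\le M\le\Lambda^{(d-1)/2}$. Let $E\subset\R^d\smallsetminus\{0\}$ be finite. For $x\in E$ let $H_x$ be a Schwartz function on $\R$ with $\widehat{H_x}$ supported in $\{|\sigma|\asymp\Lambda\}$. Put
\[
F_\tau(q)=\sum_{x\in E\cap\tau}H_x\big(q(x)/|x|^2\big),\qquad F=\sum_{\tau\in\cT_M}F_\tau .
\]
Then
\[
\|F^*\|_{L^p(\Omega_1)}\ll\Lambda^{\frac1p+\eps}M^{\frac12-\frac1p}\Big(\sum_{\tau}\|F_\tau\|_{L^p(\Omega_4)}^p\Big)^{1/p}+\Lambda^{-A}\sum_{x\in E}\|H_x\|_\infty .
\]
\end{proposition}

\begin{proof}
We may assume that $\Lambda$ is large. Take a compact set which contains $\Omega_3$ in its interior and lies in the interior of $\Omega_4$. Mollify its indicator function at scale $\Lambda^{-\eps}$ by a Schwartz function with compactly supported Fourier transform. This gives a bounded function $w$ such that $|w|\ge\frac12$ on $\Omega_3$, the $L^p$ norm of $w$ off $\Omega_4$ is $O(\Lambda^{-A})$, and $\widehat w$ is supported in a ball of radius $O(\Lambda^\eps)$ about the origin.

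The Fourier transform of $G=wF$ is supported in a ball of radius $O(\Lambda)$. Hence $\|\nabla G\|_p\ll\Lambda\|G\|_p$ by Bernstein's inequality. For $q\in\Omega_1$, the fundamental theorem of calculus gives
\[
F^*(q)^p\ll\int_{1/4}^4\big(|G|^p+|G|^{p-1}|\nabla G|\big)(sq)\,ds .
\]
Integrating in $q$ and using H\"older's inequality, we get $\|F^*\|_{L^p(\Omega_1)}\ll\Lambda^{1/p}\|G\|_p$. By the properties of $w$, it remains to prove that
\begin{equation}\label{eq:cone}
\|G\|_p\ll\Lambda^{O(\eps)}M^{\frac12-\frac1p}\Big(\sum_\tau\|wF_\tau\|_p^p\Big)^{1/p}.
\end{equation}

By the triangle inequality and symmetry, we may restrict to the sectors of index $1$ whose cubes lie in $[0,1]^{d-1}$. We identify these sectors with their cubes, which have side $\rho\ge\Lambda^{-1/2}$. Let $\gamma(t)=(1,t)\otimes(1,t)$. The Fourier transform of $wF_\tau$ is supported on matrices of the form
\[
\xi=\sigma\gamma(t)+O(\Lambda^\eps),\qquad t\in\tau,\quad|\sigma|\asymp\Lambda .
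\]
Let $m=\lceil1/\eps\rceil$, and let $\eta$ be the least power of $2$ with $\eta^m\ge\Lambda^\eps\rho$. If $\eta\ge1$, there are only $\Lambda^{O(\eps)}$ sectors and \eqref{eq:cone} is trivial. Otherwise
\[
\Lambda^{\eps-1}\le\eta^{2m}\qquad\text{and}\qquad\eta^{-2}\le\Lambda^{\eps}.
\]

Apply a smooth partition of unity in the entry $\xi_{11}$, with $O(\eta^{-2})$ intervals of length $\eta^2\Lambda$. The corresponding multipliers are uniformly bounded on $L^p$. At the cost of a factor $O(\Lambda^\eps)$ we may therefore treat a single interval. After a dilation we are dealing with functions $g_\tau$ whose frequencies have the form
\begin{equation}\label{eq:support}
\xi=\sigma\gamma(t)+O(\eta^{2m}),\qquad t\in\tau,\quad\sigma=1+O(\eta^2).
\end{equation}
For a dyadic cube $J$ write $g_J=\sum_{\tau\subset J}g_\tau$.

Let $0\le j<m$, and let $J=t_0+[0,\eta^j]^{d-1}$ be a dyadic cube. Define a linear map of $\R^d=\R\times\R^{d-1}$ by $B(x_1,x')=(x_1,\eta^{-j}(x'-x_1t_0))$. The map $\xi\mapsto B\xi B^{\mathsf T}$ has norm $O(\eta^{-2j})$ and sends $\gamma(t)$ to $\gamma(\eta^{-j}(t-t_0))$. So it sends the frequencies \eqref{eq:support} with $t\in J$ to
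\[
\gamma\big(\eta^{-j}(t-t_0)\big)+O(\eta^2).
\]
Make this change of variables and freeze the variable dual to $\xi_{11}$. Theorem \ref{thm:dec} applies in the remaining variables. Integrating its $p$-th power over the frozen variable, we obtain
\[
\|g_J\|_p\ll\eta^{-(d-1)(\frac12-\frac1p)-\eps}\Big(\sum_{J'}\|g_{J'}\|_p^p\Big)^{1/p},
\]
where $J'$ runs over the dyadic subcubes of $J$ of side $\eta^{j+1}$.

Use this for $j=0,\dots,m-1$ in turn. We arrive at cubes of side $\eta^m$, with total constant $O(\Lambda^\eps M^{\frac12-\frac1p})$. Each such cube contains $\Lambda^{O(\eps)}$ sectors, which we separate by the triangle inequality. This proves \eqref{eq:cone}. Since $\eps$ is arbitrary, the proposition follows.
\end{proof}

\section{Control over the cusp}

To apply Proposition \ref{prop:max} we need to know how many lattice points fall in one sector. An element of $\SL_d(\R)$ turns a truncated thin sector into a round body. The sector is overcrowded only if this element moves the lattice far into the cusp of $X$, and the next lemma measures how often that happens.

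\begin{lemma}\label{lem:tail}
There is a constant $C_1$ with the following property. If $n\ge1$, $\lambda\ge C_1$, and $\mathcal E$ is an ellipsoid centered at the origin of volume at most $n$, then
\[
\mu\{L:\#(L\cap\mathcal E)>\lambda n\}\ll\lambda^{-d}n^{-1}.
\]
\end{lemma}

\begin{proof}
By invariance of $\mu$ we may take $\mathcal E$ to be a ball of radius $O(n^{1/d})$. If $\#(L\cap\mathcal E)>\lambda n$, Lemma \ref{lem:schmidt}(a) gives an index $j$ with $\delta_j(L)\ll n^{j/d-1}\lambda^{-1}$. For large $C_1$ this excludes $j=0$ and $j=d$. For the other $j$, Theorem \ref{thm:mean} bounds the measure of this event by $O(n^{j-d}\lambda^{-d})$.
\end{proof}

We also need a bound for sets which are not convex. It is a truncated form of the estimates of Rogers \cite{Rog}, arranged so as to include the case $d=4$.

\begin{lemma}\label{lem:fourth}
Let $d\ge4$ and $T\ge2$. Let $Y\subset\R^d\smallsetminus\{0\}$ be a Borel set of volume $|Y|$, contained in a ball of radius $O(T)$ about the origin. Then
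\[
\int_1^2\int_\cK\#(\lambda L\cap Y)^4\,d\mu(L)\,d\lambda\ll(1+|Y|)^4\log T .
\]
\end{lemma}

\begin{proof}
For each sublattice $\Gamma\subset\Z^4$ of rank $r\ge1$, fix an $r\times4$ matrix $C_\Gamma$ whose rows are a basis of $\Gamma$. Let $h(\Gamma)$ be the largest absolute value of an $r\times r$ minor of $C_\Gamma$. It is comparable to the covolume of $\Gamma$.

View a quadruple of points of $\lambda L\cap Y$ as a $d\times4$ matrix $W$, of rank $r$ say. Choose a basis of the intersection of $\lambda L$ with the span of the quadruple. After changing this basis by an element of $\operatorname{GL}_r(\Z)$, we have $W=VC_\Gamma$ for a primitive $r$-tuple $V$ and some $\Gamma$.

Up to sign, each minor of $C_\Gamma$ is the $r$-dimensional volume spanned by $r$ columns of $W$, divided by the volume spanned by $V$. The first volume is $O(T^r)$. The second is $\gg1$, since $L\in\cK$. Thus $h(\Gamma)\ll T^4$.

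Fix $\Gamma$, and keep only the conditions on the $r$ columns of $VC_\Gamma$ which correspond to the largest minor. A linear change of variables shows that the set of $V\in(\R^d)^r$ for which these columns lie in $Y$ has volume $|Y|^rh(\Gamma)^{-d}$. By \eqref{eq:unfold}, the integral in the lemma is therefore
\[
\ll\sum_{r=1}^4|Y|^r\sum_{\substack{\operatorname{rank}\Gamma=r\\ h(\Gamma)\ll T^4}}h(\Gamma)^{-d}.
\]
Since $d\ge4$, the inner sum is $O(\log T)$ by Lemma \ref{lem:schmidt}(b).
\end{proof}

We can now estimate the exponential sums which arise from Poisson summation. The parameter $\nu$ fixes where the cusp is cut off.

\begin{proposition}\label{prop:sum}
Let $T\ge2$, $1\le N\le T^d$, $\Lambda=TN$ and $p=2d+2$. Put
\[
M=\min\big(N^d,\Lambda^{(d-1)/2}\big),\qquad n=N^d/M .
\]
Let $c$ be a smooth function with $|c^{(j)}(r)|\ll_j\Lambda^{-j}$ for all $j\ge0$ and $\Lambda/100\le r\le100\Lambda$, and let
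\[
S(L,q)=\sum_{\substack{\xi\in L\\ N\le|\xi|<2N}}c\big(T\sqrt{q(\xi)}\big)\,e\big(T\sqrt{q(\xi)}\big).
\]
Then for every $\nu\ge1$,
\begin{equation}\label{eq:sum}
\mean{S}\ll M\nu^{1-d}+T^{\eps}\Lambda^{\frac1p}M^{\frac12}n^{1-\frac1p}\nu^{\frac12}.
\end{equation}
\end{proposition}

\begin{proof}
For $\tau\in\cT_M$ let $S_\tau$ be the part of the sum with $\xi\in\tau$, and let $n_\tau=n_\tau(L)$ be its number of terms. These $\xi$ lie in a centered ellipsoid of volume $O(n)$. By Lemma \ref{lem:tail} there is a constant $C_2$ such that
\begin{equation}\label{eq:ntau}
\mu\{n_\tau>\lambda n\}\ll\lambda^{-d}n^{-1}\qquad(\lambda\ge C_2).
\end{equation}
Write $S=S_{\mathrm{main}}+S_{\mathrm{cusp}}$, where $S_{\mathrm{cusp}}$ collects the sectors with $n_\tau>C_2\nu n$. This splitting depends on $L$ but not on $q$. Since $|S_\tau|\ll n_\tau$ on $\Omega_4$, the bound \eqref{eq:ntau} gives
\[
\mean{S_{\mathrm{cusp}}}\ll\sum_\tau\int_{\{n_\tau>C_2\nu n\}}n_\tau\,d\mu\ll M\nu^{1-d}.
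\]

We claim that for $L\in\cK$,
\begin{equation}\label{eq:orth}
\|S_\tau\|_{L^2(\Omega_4)}^2\ll n_\tau .
\end{equation}
Let $\xi,\xi'$ be two vectors in the sum with $\xi'\ne\pm\xi$. Put $\ell=\min_\pm|\xi\pm\xi'|$ and $\Phi(q)=\sqrt{q(\xi)}-\sqrt{q(\xi')}$, for $q\in\Omega_5$. Every $q$-derivative of $\sqrt{q(\xi)}$ is an even function of $\xi$, homogeneous of degree one and smooth away from $0$. It is therefore Lipschitz in $\xi$, and so all derivatives of $\Phi$ are $O(\ell)$.

On the other hand $2\nabla\Phi=z\otimes z-z'\otimes z'$, where $z=q(\xi)^{-1/4}\xi$ and $z'=q(\xi')^{-1/4}\xi'$. We have $|z|\asymp|z'|\asymp N^{1/2}$ and $\xi=q(z)^{1/2}z$, and likewise for $\xi'$. Hence $\ell\ll N^{1/2}\min_\pm|z\pm z'|$, and
\[
|\nabla\Phi|\gg|z-z'|\,|z+z'|\gg N^{1/2}\min_\pm|z\pm z'|\gg\ell .
\]
Now expand $|S_\tau|^2$ and integrate it against a fixed smooth function supported in $\Omega_5$ which majorizes the indicator of $\Omega_4$. The amplitudes have bounded derivatives in $q$. By repeated integration by parts, the pair $\xi,\xi'$ contributes $O((T\ell)^{-A})$. As $L\in\cK$, the sum of these bounds over $\xi'$ is $O(1)$. The pairs with $\xi'=\pm\xi$ contribute $O(1)$ each. This proves \eqref{eq:orth}, and it follows that
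\[
\|S_\tau\|_{L^p(\Omega_4)}^p\ll n_\tau^{p-1}.
\]

Let $\chi$ be smooth, supported in $[\frac1{32},32]$, and equal to $1$ on $[\frac1{16},16]$. On $\Omega_4$ the term of $S$ indexed by $\xi$ equals $H_\xi(q(\xi)/|\xi|^2)$, where
\[
H_\xi(s)=\chi(s)\,c\big(T|\xi|\sqrt s\big)\,e\big(T|\xi|\sqrt s\big).
\]
The phase has derivative $\asymp\Lambda$. Integration by parts shows that $\widehat{H_\xi}(\sigma)\ll(\Lambda+|\sigma|)^{-A}$ outside a range $|\sigma|\asymp\Lambda$. We may thus truncate $\widehat{H_\xi}$ smoothly to such a range, with a uniformly negligible error.

Apply Proposition \ref{prop:max} to $S_{\mathrm{main}}$ for each $L\in\cK$, and then H\"older's inequality in $q$ and $L$. Up to a negligible term, we get
\[
\mean{S_{\mathrm{main}}}\ll T^\eps\Lambda^{\frac1p}M^{\frac12-\frac1p}\Big(\sum_\tau\int_{\{n_\tau\le C_2\nu n\}}n_\tau^{p-1}\,d\mu\Big)^{1/p}.
\]
By \eqref{eq:ntau} each integral is $O(n^{p-1}\nu^{p-1-d})$. Since $p-1-d=p/2$, this is the second term of \eqref{eq:sum}.
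\end{proof}

\section{Effective counting of lattice points}

We now prove Theorems \ref{thm:main} and \ref{thm:maximal}. For a positive definite form $q$ let
\[
\Delta(L,q,R)=\#\{v\in L:q(v)\le R^2\}-\omega_d(\det q)^{-1/2}R^d .
\]
The main task is to show that for large $T$,
\begin{equation}\label{eq:goal}
\int_\cK\int_{\Omega_1}\ \sup_{T/\sqrt2\le R\le\sqrt2\,T}|\Delta(L,q,R)|\,dq\,d\mu(L)\ll T^{\beta+O(\eps)}.
\end{equation}
In Step 1 we smooth the count and split it according to frequency. Step 2 treats the low frequencies through the dual lattice. Step 3 treats the high frequencies directly, and is needed only for $d\ge4$. In Step 4 we choose the cutoff $\nu$ and finish the proof.

\medskip
\noindent\textbf{Step 1. Smoothing, and decomposition into frequencies.}
Put
\[
\alpha_2=\frac{d-1}2-\theta,\qquad
\alpha_1=\begin{cases}\alpha_2&\text{if }d=2,3,\\ 1-4\theta&\text{if }d\ge4.\end{cases}
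\]
Then $\alpha_1\le\alpha_2$. Let $\Lambda_i$ be the least power of $2$ which is at least $T^{1+\alpha_i}$, so that $T^d/\Lambda_2\le T^\beta$. For $L\in\cK$, $q\in\Omega_4$ and $y\in\R$ define
\[
D(y)=\#\{v\in L:q(v)\le T^2y\}-\omega_d(\det q)^{-1/2}T^d\max(y,0)^{d/2}.
\]
Both terms are $O(T^d(1+|y|)^{d/2})$. For a Schwartz function $k$ let
\[
D_{k,\Lambda}(L,q)=\int_\R D(y)\,\Lambda k(\Lambda(1-y))\,dy .
\]

Fix a Schwartz function $\phi\ge0$ of integral $1$, with $\widehat\phi$ supported in $[-1,1]$. Let $h=T^\eps/\Lambda_2$, let $q\in\Omega_1$, and let $R$ be as in \eqref{eq:goal}. The numbers $s_\pm=T^2R^{-2}(1\pm2h)^{-1}$ lie in $[\frac14,4]$. If $|y-1|\le h$, then
\[
\{s_-q\le T^2y\}\subset\{q\le R^2\}\subset\{s_+q\le T^2y\},
\]
and the three volumes differ by $O(hT^d)$. The range $|y-1|>h$ contributes negligibly to $D_{\phi,\Lambda_2}$. Averaging over $y$, we conclude that
\begin{equation}\label{eq:sandwich}
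|\Delta(L,q,R)|\le D_{\phi,\Lambda_2}^*(L,q)+O(T^{\beta+\eps}).
\end{equation}

Let $\psi$ be a smooth, even, real function which equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. With $\Lambda$ running over powers of $2$,
\[
\widehat\phi(\sigma/\Lambda_2)=\widehat\phi(\sigma/\Lambda_2)\psi(\sigma/\Lambda_1)+\sum_{\Lambda_1<\Lambda\le\Lambda_2}\widehat\phi(\sigma/\Lambda_2)\big(\psi(\sigma/\Lambda)-\psi(2\sigma/\Lambda)\big).
\]
Accordingly
\begin{equation}\label{eq:LP}
D_{\phi,\Lambda_2}=D_{k_0,\Lambda_1}+\sum_{\Lambda_1<\Lambda\le\Lambda_2}D_{k_\Lambda,\Lambda}.
\end{equation}
The functions $k_0$ and $k_\Lambda$ are real and lie in a bounded subset of the Schwartz space. Each $\widehat{k_\Lambda}$ is supported in $\{\frac12\le|\sigma|\le2\}$. The sum in \eqref{eq:LP} has $O(\log T)$ terms, and is empty for $d=2,3$.

\medskip
\noindent\textbf{Step 2. Low frequencies and the dual lattice.}
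Let $\kappa$ be a smooth real function supported in $(\frac12,2)$ and equal to $1$ near $1$. Inserting $\kappa(y)$ in the integral defining $D_{k_0,\Lambda_1}$ changes it by a negligible amount. The result is a sum over $L$ of a smooth compactly supported function, minus the integral of that function.

The Fourier transform of the indicator of the unit ball, at radius $r\gg1$, has the form $\operatorname{Re}(a(r)e(r))$ with $|a^{(j)}(r)|\ll_jr^{-(d+1)/2-j}$. Poisson summation therefore gives, up to a negligible error,
\begin{equation}\label{eq:poisson}
D_{k_0,\Lambda_1}(L,q)=\frac{T^d}{\sqrt{\det q}}\operatorname{Re}\sum_{\xi\in L^*\smallsetminus\{0\}}b\big(T\sqrt{q^{-1}(\xi)}\big)\,e\big(T\sqrt{q^{-1}(\xi)}\big),
\end{equation}
where
\[
b(r)=\int\kappa(y)\,\Lambda_1k_0(\Lambda_1(1-y))\,y^{d/2}\,a(r\sqrt y)\,e\big(r(\sqrt y-1)\big)\,dy .
\]
The substitution $\sqrt y=1+z/\Lambda_1$ turns this into
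\[
b(r)=\int K_0(z)\,a\big(r(1+z/\Lambda_1)\big)\,e(rz/\Lambda_1)\,dz .
\]
Here $K_0$ is bounded in the Schwartz space and supported where $1+z/\Lambda_1\asymp1$. Differentiating in $r$ and integrating by parts in $z$, we obtain
\[
|b^{(j)}(r)|\ll_jr^{-(d+1)/2-j}(1+r/\Lambda_1)^{-A}.
\]

It follows that the terms of \eqref{eq:poisson} with $|\xi|>T^{\alpha_1+\eps}$ have a negligible sum. Those with $|\xi|<1$ contribute $O(T^{(d-1)/2})$, since $L^*\in\cK$. We split the others into shells $N\le|\xi|<2N$, where $N$ is a power of $2$. Let $S_N$ be the sum of Proposition \ref{prop:sum} with $c=(TN)^{(d+1)/2}b$. Changing variables from $(L,q)$ to $(L^*,q^{-1})$, we find
\begin{equation}\label{eq:low}
\mean{D_{k_0,\Lambda_1}}\ll T^{\frac{d-1}2}\Big(1+\sum_{1\le N\le T^{\alpha_1+\eps}}N^{-\frac{d+1}2}\mean{S_N}\Big).
\end{equation}

\medskip
\noindent\textbf{Step 3. High frequencies.}
Let $d\ge4$ and $\Lambda_1<\Lambda\le\Lambda_2$. Write $\Lambda=TN$, so that $N\ge T^{1-4\theta}$.

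Since $\widehat{k_\Lambda}$ vanishes near the origin, all moments of $k_\Lambda$ vanish. Hence the volume term contributes negligibly to $D_{k_\Lambda,\Lambda}$. For the same reason $K(t)=\int_{-\infty}^tk_\Lambda$ is bounded in the Schwartz space, with $\widehat K$ supported in $\{\frac12\le|\sigma|\le2\}$. Up to a negligible error, on $\Omega_4$ we have
\[
D_{k_\Lambda,\Lambda}(L,q)=F(L,q):=\sum_{\substack{v\in L\\ T/8\le|v|\le8T}}K\big(\Lambda(1-q(v)/T^2)\big).
\]
This has the form required in Proposition \ref{prop:max}, with $H_v(s)=K(\Lambda(1-s|v|^2/T^2))$.

We take $p=4$ and $M=T^d/\Lambda=T^{d-1}/N$. Then $M\ge1$, because $N\le2T^{\alpha_2}$. The condition $M\le\Lambda^{(d-1)/2}$ is equivalent to $N\ge T^{1-2/(d+1)}$, and it holds because $4\theta\le\frac2{d+1}$.

For $\tau\in\cT_M$ let
\[
Y_{\tau,q}=\{v\in\tau:\ |q(v)/T^2-1|\le T^\eps/\Lambda\}.
\]
For $q\in\Omega_6$ this set has volume $O(T^{d+\eps}/(\Lambda M))=O(T^\eps)$. For $q\in\Omega_4$ we have $|F_\tau(L,q)|\ll1+\#(L\cap Y_{\tau,q})$. Moreover $\#(L\cap Y_{\tau,\lambda^2q})=\#(\lambda L\cap Y_{\tau,q})$, and $\Omega_4\subset\lambda^2\Omega_6$ for $1\le\lambda\le2$. By Lemma \ref{lem:fourth},
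\[
\int_\cK\|F_\tau\|^4_{L^4(\Omega_4)}\,d\mu\ll1+\int_{\Omega_6}\int_1^2\int_\cK\#(\lambda L\cap Y_{\tau,q})^4\,d\mu\,d\lambda\,dq\ll T^{O(\eps)}.
\]
Proposition \ref{prop:max} and H\"older's inequality now give
\begin{equation}\label{eq:high}
\mean{D_{k_\Lambda,\Lambda}}\ll T^{O(\eps)}\Lambda^{\frac14}M^{\frac12}=T^{\frac{d-1}2+O(\eps)}(T/N)^{\frac14}\le T^{\beta+O(\eps)}.
\end{equation}

\medskip
\noindent\textbf{Step 4. Choice of the cutoff, and conclusion.}
We claim that for $N=T^\alpha$ with $0\le\alpha\le\alpha_1+\eps$,
\begin{equation}\label{eq:target}
\mean{S_N}\ll T^{O(\eps)}U,\qquad\text{where }U=T^\theta N^{\frac{d+1}2}.
\end{equation}
Put
\[
\alpha_*=\frac1{d^2+d-1},\qquad\alpha_0=\frac{d-1}{d+1},
\]
and observe that $\alpha_*<\alpha_0<\alpha_1$ and
\begin{equation}\label{eq:theta}
\theta=\frac{(d-1)\alpha_*}2=\frac{1-d\alpha_*}{2d+2}.
\end{equation}
If $\alpha\le\alpha_*$ then $N^d\le U$, and \eqref{eq:target} is trivial.

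Let $\alpha>\alpha_*$, and write $x=\alpha-\alpha_*$ and $x'=\max(\alpha-\alpha_0,0)$. In the notation of Proposition \ref{prop:sum} we have $n=T^{(d+1)x'/2}$. Using \eqref{eq:theta} we compute
\begin{alignat*}{2}
M&=UT^{E_1},&\qquad E_1&=\frac{(d-1)x}2-\frac{(d+1)x'}2,\\
\Lambda^{\frac1p}M^{\frac12}n^{1-\frac1p}&=UT^{E_2},&\qquad E_2&=-\frac{dx}{2d+2}+\frac{dx'}4 .
\end{alignat*}
Choose $\nu=\max(1,T^{E_1/(d-1)})$. The first term of \eqref{eq:sum} is then at most $U$. The second is at most $T^\eps U$, provided that $E_2\le0$ and $2(d-1)E_2+E_1\le0$. These two conditions read
\begin{equation}\label{eq:conditions}
(d+1)x'\le2x,\qquad(d^2-2d-1)(d+1)x'\le(d-1)^2x .
\end{equation}
Both hold if $x'/x\le\frac1{d+1}$. When $d=3$, both are equivalent to $x'/x\le\frac12$.

The ratio $x'/x$ is nondecreasing in $\alpha$, so it suffices to evaluate it at $\alpha=\alpha_1$.
\begin{itemize}
\item For $d=2$ we have $\alpha_1=\frac25$, $x=\frac15$ and $x'=\frac1{15}$. The ratio is $\frac13$.
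\item For $d=3$ we have $\alpha_1=\frac{10}{11}$, $x=\frac9{11}$ and $x'=\frac9{22}$. The ratio is $\frac12$.
\item For $d\ge4$ we have $x=\frac{d^2-d}{d^2+d-1}$ and $x'=\frac{2d}{(d+1)(d^2+d-1)}$. The ratio is $\frac2{d^2-1}$, which is less than $\frac1{d+1}$.
\end{itemize}
Thus \eqref{eq:conditions} holds for $\alpha\le\alpha_1$. Increasing $\alpha$ by at most $\eps$ changes $E_1$ and $E_2$ by $O(\eps)$, and \eqref{eq:target} follows.

By \eqref{eq:low} and \eqref{eq:target} we have $\mean{D_{k_0,\Lambda_1}}\ll T^{\beta+O(\eps)}$. Combining this with \eqref{eq:sandwich}, \eqref{eq:LP} and \eqref{eq:high} proves \eqref{eq:goal}.

\begin{proof}[Proof of Theorem \ref{thm:maximal}]
The remainder is bounded on $\cK\times\Omega_1$ for bounded radii. Summing \eqref{eq:goal} over dyadic scales therefore gives
\begin{equation}\label{eq:summed}
\int_{\Omega_1}\int_\cK\ \sup_{R\le2T}|\Delta(L,q,R)|\,d\mu(L)\,dq\ll T^{\beta+O(\eps)}.
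\end{equation}
Write $q\in\Omega_1$ as $q(v)=t^2|gv|^2$, where $t^2\in[\frac12,2]$ and $g\in\SL_d(\R)$ is positive definite. Then $g$ ranges over a compact set, and $\Delta(L,q,R)=\Delta(gL,R/t)$.

Given a compact set $\cK_0\subset X$, choose $\cK$ to contain $g^{-1}\cK_0$ for all these $g$. By invariance of $\mu$, for each $q$ the inner integral in \eqref{eq:summed} is at least $\int_{\cK_0}\sup_{R\le T}|\Delta(L,R)|\,d\mu(L)$. Since $\eps$ is arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:maximal} and Markov's inequality,
\[
\mu\Big\{L\in\cK:\ \sup_{R\le2^j}|\Delta(L,R)|>2^{j(\beta+2\eps)}\Big\}\ll2^{-j\eps}.
\]
These bounds are summable in $j$. By the Borel--Cantelli lemma, almost every $L\in\cK$ lies in only finitely many of these sets, and so satisfies $\Delta(L,R)\ll_{L,\eps}R^{\beta+2\eps}$ for $R\ge1$. Finally, let $\eps$ tend to zero along a sequence, and let $\cK$ run through a countable exhaustion of $X$.
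\end{proof}

\end{document}
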